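# Lattice orbits equidistribute down to the pigeonhole scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let SLₙ(ℤ) act on k-frames in ℝⁿ, where 1 ≤ k < n. We prove that the equidistribution theorems of Ledrappier and Gorodnik persist, for almost every orbit and target, in balls shrinking at any polynomial rate below the pigeonhole limit. Hence the generic Diophantine exponent is (n−k)(n−1)/(nk). This solves a problem of Laurent in all dimensions. For n = 2 the proof applies to every lattice and gives the exponent 1/2 conjectured by Laurent and Nogueira. Along the way we prove the conjecture of Habegger, Ostafe and Shparlinski on integer matrices with a given characteristic polynomial.

## 1. Introduction

Let $G=\mathrm{SL}_n(\mathbb R)$, $1\le k<n$ and $m=n-k$. Let $\mathcal X$ be the space of real $n\times k$ matrices of rank $k$. Fix a lattice $\Gamma\subset G$ and arbitrary norms on the matrix spaces. For $x,y\in\mathcal X$ put
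$$N(x,y;T,\epsilon)=\#\{\gamma\in\Gamma:\ \|\gamma\|\le T,\ \|\gamma x-y\|\le\epsilon\}.$$

For fixed small $\epsilon$ and a dense orbit, this number is asymptotic to a multiple of $T^{m(n-1)}$. That is due to Ledrappier [Le] and Nogueira [No] for $n=2$, and to Gorodnik [Go] in general. Gorodnik and Weiss [GW] extended the theory to other homogeneous spaces, and Guilloux [Gu] to $S$-arithmetic groups.

The basic quantitative question is how fast $\epsilon$ may shrink. By the pigeonhole principle, it cannot typically be much smaller than $T^{-\mu_0}$, where
$$\mu_0=\frac{m(n-1)}{nk}.$$
Let $\mu(x,y)$ be the supremum of the $\mu$ for which $\|\gamma x-y\|\le\|\gamma\|^{-\mu}$ has infinitely many solutions. Let $\hat\mu(x,y)$ be the supremum of the $\mu$ for which $N(x,y;T,T^{-\mu})\ge1$ for all large $T$.

**Previous results.**

- For $\mathrm{SL}_2(\mathbb Z)$, Laurent and Nogueira [LN1] proved $1/3\le\mu\le1/2$ almost everywhere and predicted $\mu=\hat\mu=1/2$. In [LN2] they conjectured the generic value $1/2$ for all lattices in $\mathrm{SL}_2(\mathbb R)$. Lower bounds for general lattices are due to Maucourant and Weiss [MW] and to Kelmer [Ke].
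- For $k=1$ and $n\ge3$, the work of Ghosh, Gorodnik and Nevo [GGN1] places the generic exponent between $(n-1)/n$ and $(n-1)^2/n$. In [GGN2] they record its exact value for the linear action as open for every lattice and every dimension.
- For $\mathrm{SL}_n(\mathbb Z)$, Laurent [La] proved $\mu\le\mu_0$ almost everywhere. His Problem 3 asks for equality for every pair $(n,k)$, or for at least one.

**Theorem 1.** *Let $\Gamma$ be a lattice in $G$. If $n\ge3$, assume it is commensurable with $\mathrm{SL}_n(\mathbb Z)$. There is a positive function $c(x,y)$, given by (12), such that the following hold for almost every $(x,y)\in\mathcal X^2$.*

*(a) For every $0<\mu<\mu_0$, as $\epsilon\to0$ and uniformly in $T\ge\epsilon^{-1/\mu}$,*
$$N(x,y;T,\epsilon)\sim c(x,y)\,T^{m(n-1)}\epsilon^{nk}.$$

*(b) For every $\mu>\mu_0$, we have $N(x,y;T,T^{-\mu})=0$ for all large $T$.*

*In particular, $\mu(x,y)=\hat\mu(x,y)=\mu_0$.*

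Part (b) is the easy, known direction. We do not treat other lattices for $n\ge3$, or other local fields.

The arithmetic input for (a) is a refinement of the following theorem.

**Theorem 2.** *For every monic $P\in\mathbb Z[X]$ of degree $n$ and every $H\ge1$, the number of $A\in M_n(\mathbb Z)$ with $\|A\|\le H$ and characteristic polynomial $P$ is $O_{n,\eta}(H^{n(n-1)/2+\eta})$, for every $\eta>0$.*

This is Conjecture 1.1 of Habegger, Ostafe and Shparlinski [HOS]. The exponent is sharp, by the asymptotic formula of Eskin, Mozes and Shah [EMS] for a fixed irreducible $P$. In [HOS] the conjecture is proved for $n=2$, and the exponents $4$ for $n=3$ and $n^2-n-1$ for $n\ge4$ are obtained. Browning, Gundlach and Sawin [BGS] recently improved the last exponent. See also [Ha] for $n=3$, and [LSZ].

**Method.** We pass by duality to $\Gamma\backslash G$ and bound a variance. As in work of Sarnak and Xue [SX] and of Jana and Kamber [JK], an estimate on average replaces an optimal spectral gap.

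Section 2 counts matrices by putting them in Hessenberg form and unfolding, an idea related to [JZ]. Section 3 deduces a second moment bound that is sharp up to $T^\eta$. On its own, this reaches only a proportion $T^{-\eta}$ of the targets. Section 4 upgrades it to a power-saving variance bound, using a differential equation that comes from Capelli's operator $\det(M)\det(\partial/\partial M)$. Section 5 concludes.

**Notation.** In Sections 2–4, $\|\cdot\|$ is the Euclidean operator norm. Singular values are $\sigma_1\ge\sigma_2\ge\cdots$, so $\|\wedge^jA\|=\sigma_1\cdots\sigma_j$. The number $\eta>0$ is arbitrarily small, and implied constants may depend on it.

## 2. Matrices with a given characteristic polynomial

Put $w_j^\epsilon(A)=\prod_{i\le j}\max(\epsilon,\sigma_i(A))$.

**Proposition 3.** *Let $B\ge2$, $1/B\le\epsilon\le1$ and $S_1,\dots,S_{n-1}>0$. Let $P\in\mathbb Z[X]$ be monic of degree $n$, vanishing to order $e\ge0$ at $0$. The number $\mathcal N$ of $A\in M_n(\mathbb Z)$ with characteristic polynomial $P$, $\|A\|\le B$, and $w_j^\epsilon(A)\le S_j$ for all $j<n$, satisfies*
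$$\mathcal N\ll_{n,\eta}B^\eta\,\epsilon^{-\binom e2}S_1\cdots S_{n-1}.$$

Theorem 2 is the case $\epsilon=1$, $S_j=H^j$, $B=2H$. In the proof, $C$ denotes constants depending only on $n$.

### Step 0. Reductions

There are $O(1)$ possibilities for the nonconstant invariant factors $P_r\mid\cdots\mid P_1$ of $A$ over $\mathbb Q$, so we fix them. Put $Q_a=P_a\cdots P_r$.

Choose $\tau\in\{0,\epsilon,\dots,n\epsilon\}$ at distance at least $\epsilon/2$ from every root of $P$. Then $|\tau-\alpha|\gg\max(\epsilon,|\alpha|)$ for each root $\alpha$. The product of the nonzero roots of $Q_a$ is a nonzero integer, and $Q_a$ vanishes at $0$ to order at most $\max(0,e-a+1)$. Therefore
$$|P(\tau)|\gg B^{-n},\qquad \prod_{a\ge2}|Q_a(\tau)|\gg\epsilon^{\binom e2}.\tag{1}$$

Let $\mathcal E$ be the set of real matrices $X$ with $\|X\|\le CB$ and $\|\wedge^j(X-\tau)\|\le CS_j$ for $j<n$. It is invariant under orthogonal conjugation. Fix a compact neighbourhood $\Omega_0$ of $1$ in $\mathrm{GL}_n(\mathbb R)$. For suitable $C$, every counted $A$ satisfies $gAg^{-1}\in\mathcal E$ for all $g\in\Omega_0$.

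### Step 1. Adapted matrices

Split $\{1,\dots,n\}$ into consecutive blocks of lengths $\deg P_1,\dots,\deg P_r$. Let $\mathcal J$ be the set of their first indices. Write $X[i]=(X_{st})_{s,t\ge i}$. Call $X$ *adapted* if:

- $X_{ij}=0$ for $j<i-1$;
- for $i\ge2$, we have $X_{i,i-1}=0$ exactly when $i\in\mathcal J$;
- $P_a(X[i])=0$ when $i$ is the first index of block $a$.

These conditions are invariant under upper triangular conjugation. The $a$-th diagonal block is cyclic and is killed by $P_a$. So in the last condition, $X[i]$ has characteristic polynomial $Q_a$.

*For $i\in\mathcal J$, row $i$ of an adapted matrix is determined by the rows below it.* To see this, let $D$ and $D'=D+v\phi$ be two candidates for $X[i]$, where $v$ is the first basis vector and $\phi$ is a row vector. With $d=\deg P_a$, telescoping gives
$$0=P_a(D')-P_a(D)=\sum_{s=0}^{d-1}D^sv\,\phi\,q_s(D'),$$
where the $q_s$ are polynomials and $q_{d-1}=1$. The vectors $v,Dv,\dots,D^{d-1}v$ are independent, so $\phi=0$.

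### Step 2. Many bases are adapted

Let $U$ be the upper unitriangular group. Write $g=o\ell u$ with $o$ orthogonal, $\ell=\mathrm{diag}(\ell_1,\dots,\ell_n)$ positive, and $u\in U$. Put
$$\omega(g)=\prod_{i\in\mathcal J}\prod_{j>i}\ell_j/\ell_i .$$
We claim that every counted $A$ satisfies
$$\sum_\gamma\omega(\gamma)\gg1,\tag{2}$$
where the sum is over $\gamma\in\mathrm{GL}_n(\mathbb Z)/U(\mathbb Z)$ such that $\gamma^{-1}A\gamma$ is adapted and $B^{-C}\le\ell_i(\gamma)\le B^C$ for all $i$.

We build rational flags one block at a time. Suppose we have reached an invariant subspace $W$ of dimension $i-1$, such that $A$ has invariant factors $P_a,\dots,P_r$ on $\mathbb Q^n/W$. Let $\Lambda$ be the image of $\mathbb Z^n$ in this quotient, with the quotient Euclidean norm, and put $d=n-i+1$. The lattice $\Lambda$ is generated by $n$ vectors of length at most $1$. So for $L\ge2n$ it has $\asymp L^d/\operatorname{covol}\Lambda$ points of length at most $L$.

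Any proper subspace contains $O(L^{d-1}/\operatorname{covol}\Lambda)$ of these points. Indeed, translating them by the multiples $0,1,\dots,\lfloor L\rfloor$ of a generator outside the subspace gives disjoint sets in the ball of radius $2L$.

Call $v\in\Lambda$ *good* if its annihilator in $\mathbb Q[X]$ is $(P_a)$. The other vectors lie in at most $n$ proper subspaces. Thus, for a large constant $L=L(n)$,
$$\sum_{v\text{ good},\ |v|\le L}\frac{\operatorname{covol}\Lambda}{|v|^d}\gg1.\tag{3}$$
This remains true if $v$ is required to be primitive. For $d\ge2$ we lose at most a factor $\zeta(d)$. For $d=1$ a generator contributes $1$.

For each such primitive $\pm v$, extend the flag by adjoining successively $v,Av,\dots,A^{\deg P_a-1}v$. A cyclic submodule of maximal order is a direct summand. So the new quotient has invariant factors $P_{a+1},\dots,P_r$, and we can continue.

Each resulting complete flag is spanned by the initial columns of some $\gamma\in\mathrm{GL}_n(\mathbb Z)$, and $\gamma^{-1}A\gamma$ is adapted. Different choices give different flags. Since $|v|=\ell_i$ and $\operatorname{covol}\Lambda=\ell_i\cdots\ell_n$, the product of the weights in (3) is $\omega(\gamma)$.

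Finally, reducing a lift of each $v$ modulo the earlier vectors shows inductively that the flag is spanned by integer vectors of length at most $B^C$. So the covolumes $\ell_1\cdots\ell_j$ lie in $[1,B^C]$. This proves (2).

The subdiagonal entries $c_i$ of $\gamma^{-1}A\gamma$ satisfy $|c_i|\ell_i/\ell_{i-1}\le\|A\|$. Hence also $|c_i|\le B^C$.

### Step 3. Unfolding

For $g\in\Omega_0$ we have $\ell_i(g\gamma)\asymp\ell_i(\gamma)$. Sum (2) over $A$, integrate over $g\in\Omega_0$, and unfold to $\mathrm{GL}_n(\mathbb R)/U(\mathbb Z)$. Haar measure is $\prod_{i<j}(\ell_i/\ell_j)\,do\,d^\times\ell\,du$, so
$$\mathcal N\ll\int_{[B^{-C},B^C]^n}\ \prod_{i\notin\mathcal J}\prod_{j>i}\frac{\ell_i}{\ell_j}\ \sum_c I(\ell,c)\ d^\times\ell.\tag{4}$$
Here $c=(c_i)_{i\notin\mathcal J}$ runs over integers with $1\le|c_i|\le B^C$. The quantity $I(\ell,c)$ is the measure, counting times Lebesgue, of the set of pairs $(A,u)$ such that:

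- $A$ is integral and adapted, with $A_{i,i-1}=c_i$ for $i\notin\mathcal J$;
- $u\in U$ has all entries above the diagonal in $[0,1)$;
- $X=\ell uAu^{-1}\ell^{-1}$ belongs to $\mathcal E$.

### Step 4. Integration row by row

Let $X^{(i)}$ consist of rows $i,\dots,n$ of $X-\tau$. By (1), its singular values lie in $[B^{-C},B^C]$. At the cost of a factor $O((\log B)^C)$, we may therefore fix numbers $w_{ij}$ and assume
$$w_{ij}\le\|\wedge^jX^{(i)}\|<2w_{ij}\qquad(2\le i\le n,\ 1\le j\le n-i+1).$$
Put $w_{i0}=1$, $\Pi_i=\prod_jw_{ij}$ and $\Pi_{n+1}=1$.

For $i=n,n-1,\dots,2$ in turn, we choose the row vectors $\mathbf a=(A_{ij})_{j\ge i}$ and $\theta=(u_{i-1,j})_{j\ge i}$. Both have length $d=n-i+1$. Let $Z=uAu^{-1}$, and set $c_i=0$ for $i\in\mathcal J$. Row $i$ of the identity $Zu=uA$ reads
$$(Z_{ij})_{j\ge i}\;u[i]=\mathbf a-c_i\theta+\sum_{l>i}u_{il}(A_{lj})_{j\ge i}.\tag{5}$$
The matrix $u[i]$ and the last sum are fixed by earlier choices. In particular, row $i$ of $X$ is known after stage $i$.

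*Suppose $i\notin\mathcal J$.* If a prime $p$ divides $c_i$, then $A$ is block triangular modulo $p$. So the characteristic polynomial of $A[i]$ divides $P$ modulo $p$, and its trace has at most $2^n$ possible values modulo $p$. Given the lower rows, $\mathbf a$ therefore lies in a set of residue classes modulo $c_i$ of density at most
$$\rho(c_i)=\prod_{p\mid c_i}2^n/p .$$
As $\mathbf a$ runs through one class and $\theta$ through $[0,1)^d$, the vector $\mathbf a-c_i\theta$ covers $\mathbb R^d$ once, with density $|c_i|^{-d}$.

Let $\mathbf x\in\mathbb R^d$ be the part of row $i$ of $X-\tau$ in the columns $j\ge i$. We have $\det u[i]=1$ and $X_{ij}=Z_{ij}\ell_i/\ell_j$. By (5), the distribution of $\mathbf x$ is at most $\rho(c_i)\prod_{j>i}(\ell_j/\ell_i)$ times Lebesgue measure.

The $d-1$ rows of $X^{(i+1)}$ are supported in the same $d$ columns. After an orthogonal change of rows they are $s_1f_1,\dots,s_{d-1}f_{d-1}$, where $f_1,\dots,f_d$ is an orthonormal basis and $s_1\ge s_2\ge\cdots$. For $1\le j\le d$,
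$$s_1\cdots s_{j-1}\,|\langle\mathbf x,f_j\rangle|\le\|\wedge^jX^{(i)}\|.$$
Hence $|\langle\mathbf x,f_j\rangle|\le2w_{ij}/w_{i+1,j-1}$, which confines $\mathbf x$ to a box of volume $O(\Pi_i/\Pi_{i+1})$. So the admissible choices at stage $i$ have measure
$$\ll\rho(c_i)\,\frac{\Pi_i}{\Pi_{i+1}}\prod_{j>i}\frac{\ell_j}{\ell_i}.\tag{6}$$

*Suppose $i$ is the first index of block $a\ge2$.* By Step 1, $\mathbf a$ is determined, so the choices have measure at most $1$. Also $\|\wedge^jX^{(i)}\|\ge\|\wedge^jX^{(i+1)}\|$ for $j<d$, and $\|\wedge^dX^{(i)}\|=|Q_a(\tau)|$. Thus
$$1\ll|Q_a(\tau)|^{-1}\,\Pi_i/\Pi_{i+1}.$$

The first row of $A$ is also determined. Multiplying over the stages, the ratios telescope to $\Pi_2\ll S_1\cdots S_{n-1}$. The factors $\ell_j/\ell_i$ in (6) cancel those in (4). Using (1), we obtain
$$\mathcal N\ll(\log B)^C\epsilon^{-\binom e2}S_1\cdots S_{n-1}\Big(\sum_{1\le c\le B^C}\rho(c)\Big)^{n}.$$
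The last sum is $O(B^{C\eta})$, because
$$\sum_{c\ge1}\rho(c)c^{-\eta}=\prod_p\Big(1+\frac{2^n}{p(p^\eta-1)}\Big)<\infty.$$
This proves Proposition 3 and Theorem 2. ∎

## 3. The second moment

Let $\Gamma$ be as in Theorem 1. Normalize Haar measure so that $Y=\Gamma\backslash G$ has mass $1$. Write the identity matrix as $(E,E')$, where $E$ consists of its first $k$ columns.

For a bounded, compactly supported function $F$ on $M_n(\mathbb R)$ and $R\ge1$, define
$$K_RF(g,h)=\sum_{\gamma\in\Gamma}F(R^{-1/n}h^{-1}\gamma g).$$
We regard it as an element of $L^2(Y\times\Omega)$, where $\Omega\subset G$ is a fixed compact set.

Haar measure on $G$ is $\kappa\,\delta(\det M-1)\,dM$ for a constant $\kappa>0$, where $\delta$ is the Dirac distribution. Hence
$$\int_YK_RF(g,h)\,dg=\kappa R^{n-1}\int F(M)\,\delta(\det M-1/R)\,dM.\tag{7}$$

We use the following fact.

**(D)** On $M_m(\mathbb R)$, the measures $\delta(\det Z-t)\,dZ$ are locally bounded uniformly in $t\in\mathbb R$, and are vaguely continuous in $t$.

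For $m=1$ this is clear. For $m\ge2$, integrate first over the last column. This gives a hyperplane integral divided by $|Z_1\wedge\dots\wedge Z_{m-1}|$. The reciprocal of this norm is locally integrable, by Gram–Schmidt and the local integrability of $|v|^{-1}$ in dimension at least $2$. Dominated convergence gives (D).

Fix $C\ge1$, assume $C\epsilon\le1/2$, and put
$$\mathcal B=\{M:\ \|M\|\le C,\ \|ME-E\|\le C\epsilon\},\qquad V=V(R)=R^{n-1}\epsilon^{nk}.$$
Implied constants may now depend on $C$, $\Omega$ and $\Gamma$. By (7) and (D),
$$\int_YK_R1_{\mathcal B}(g,h)\,dg\ll V.\tag{8}$$

**Proposition 4.** *If $V\ge1$, then $\|K_R1_{\mathcal B}\|_2\ll R^\eta V$.*

*Proof.* The hypothesis implies $\epsilon\ge1/R$. Put $\mathsf H(A)=\prod_i\max(1,\sigma_i(A))$. Unfolding gives
$$\|K_R1_{\mathcal B}\|_2^2=\kappa R^{n-1}\sum_{\gamma\in\Gamma}\int_\Omega\int1_{\mathcal B}(M)1_{\mathcal B}(DM)\,\delta(\det M-1/R)\,dM\,dh,$$
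where $D=h^{-1}\gamma h$.

Let $L=(1+D^{\mathsf T}D)^{1/2}$, so that $\det L\asymp\mathsf H(\gamma)$. On the support of the integrand, $\|LM\|\ll1$. Taking determinants gives $\mathsf H(\gamma)\ll R$.

Write $M=(z,Z)$ with $z=ME$, and substitute $Z'=LZ$. By (D), the integral over $Z$ is
$$\ll(\det L)^{1-m}\,\|\wedge^k(Lz)\|^{-1}\ll\mathsf H(\gamma)^{1-m}.$$

The variable $z$ ranges over a ball about $E$ of volume $O(\epsilon^{nk})$, and $\|(\gamma-1)hz\|\ll\epsilon$. For each such $z$, the image of Haar measure on $\Omega$ under $h\mapsto hz$ has uniformly bounded density and is supported in a fixed compact set $\mathcal K\subset\mathcal X$. Thus $\|K_R1_{\mathcal B}\|_2^2\ll V\Sigma$, where
$$\Sigma=\sum_{\mathsf H(\gamma)\ll R}\mathsf H(\gamma)^{1-m}v(\gamma),\qquad v(\gamma)=\operatorname{vol}\{z\in\mathcal K:\|(\gamma-1)z\|\le C'\epsilon\}.$$
It suffices to prove $\Sigma\ll R^\eta V$.

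**Case 1: $\Gamma=\mathrm{SL}_n(\mathbb Z)$.** The identity contributes $O(1)$. Otherwise let $A=\gamma-1$. Then
$$\sigma_1(A)\ge1,\qquad\mathsf H(A)\asymp\mathsf H(\gamma),\qquad v(\gamma)\ll\mathsf H(A/\epsilon)^{-k}.$$
If $v(\gamma)\ne0$, then $A$ has norm $O(\epsilon)$ on a $k$-dimensional subspace, so $\sigma_{m+1}(A)\ll\epsilon$. Consequently
$$\epsilon^{-1}\le\mathsf H(A/\epsilon)/\mathsf H(A)\ll\epsilon^{-m}.$$
We may thus split the sum into $O((\log R)^2)$ classes on which
$$\mathsf H(A)\asymp S,\qquad\mathsf H(A/\epsilon)\asymp S\epsilon^{-q},$$
with real numbers $1\le S\le R$ and $1\le q\le m$. On such a class,
$$w_j^1(A)\ll S,\qquad w_j^\epsilon(A)\le\min\big(\mathsf H(A),\epsilon^j\mathsf H(A/\epsilon)\big)\ll S_j:=S\epsilon^{(j-q)_+}.$$

Fix also the number $d$ of nonzero eigenvalues of $A$, counted with multiplicity. The characteristic polynomial is $X^n+p_1X^{n-1}+\dots+p_dX^{n-d}$, with $|p_j|\ll S_j$. If $d\ge1$, then $p_d\ne0$ forces $S_1\ge\dots\ge S_d\gg1$. The equation $\det(1+A)=1$ determines $p_1$ from the other coefficients. So there are $O(\prod_{j=2}^dS_j)$ possible polynomials.

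Apply Proposition 3 to each, once with parameter $1$ and once with parameter $\epsilon$. The contribution to $\Sigma$ is
$$\ll R^\eta\,S^{1-m}\,(S\epsilon^{-q})^{-k}\prod_{j=2}^dS_j\cdot\min\Big(S^{n-1},\ \epsilon^{-\binom{n-d}2}\prod_{j=1}^{n-1}S_j\Big).\tag{9}$$

We claim that (9) is at most $R^\eta S^{(d-1)_+}\epsilon^{dk}$. If $q\ge d$, use the first term of the minimum. If $q\le d$, use the second. We then need
$$\sum_{j=2}^d(j-q)_++\sum_{j=1}^{n-1}(j-q)_+-\binom{n-d}2\ \ge\ (d-q)k\qquad(1\le q\le\min(d,m)).$$
Both sides are affine between consecutive integers. At an integer $q$, the left side is
$$\binom{d-q+1}2+\binom{n-q}2-\binom{n-d}2=(d-q)(n-q),$$
and $n-q\ge k$. This proves the claim.

Since $(d-1)_+\le d(n-1)/n$, we have $S^{(d-1)_+}\epsilon^{dk}\le V^{d/n}\le V$. This finishes Case 1.

If $\Gamma$ is commensurable with $\mathrm{SL}_n(\mathbb Z)$, it lies in finitely many cosets $\gamma_i\mathrm{SL}_n(\mathbb Z)$. The proposition for $\Gamma$ follows by replacing $h$ with $\gamma_i^{-1}h$ and comparing norms on a common finite cover.

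**Case 2: $n=2$ and $\Gamma$ is arbitrary.** Here $m=1$ and $V=R\epsilon^2$. The terms with $\|\gamma\|\le2$ contribute $O(1)$.

For the others, suppose $\|\gamma\|\asymp S$. Then $v(\gamma)\ll\epsilon/S$. Also, $v(\gamma)\ne0$ forces $|\operatorname{tr}\gamma-2|=|\det(\gamma-1)|\ll S\epsilon$. With $L=1+S\epsilon$, it is therefore enough to prove
$$\#\{\gamma:\ \|\gamma\|\asymp S,\ |\operatorname{tr}\gamma|\ll L\}\ll SL\log(2S).\tag{10}$$

A rotation conjugates such a $\gamma$ to $\begin{pmatrix}a&b\\c&a\end{pmatrix}$ with $|c|\le|b|$. Since $|a|\ll L$ and $bc=a^2-1$, we have $|c|\ll L^2/S$. Put $r=S/L$. A further conjugation by $\mathrm{diag}(r^{1/2},r^{-1/2})$ reduces the norm to $O(L)$. This persists when the conjugating element is multiplied on the right by a bounded element. So the left side of (10) is
$$\ll\int_{\|g\|^2\ll r}\#\{\gamma:\|g^{-1}\gamma g\|\ll L\}\,dg\ \ll\ L^2\int_{\|g\|^2\ll r}\iota(g)\,dg,$$
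where $\iota(g)=\#\{\gamma:\|g^{-1}\gamma g\|\le2\}$. In the second inequality we covered the norm ball of radius $O(L)$ by $O(L^2)$ translates of a small neighbourhood of $1$.

The function $\iota$ descends to $Y$. By packing, the ball $\|g\|^2\ll r$ covers each point of $Y$ at most $O(r)$ times. It reaches height $O(r)$ in the cusps. At height $t$ we have $\iota\ll t$, and the measure is $O(dt/t^2)$. So the last integral is $O(r\log(2S))$, which proves (10). ∎

## 4. From an upper bound to a power saving

Fix $\varphi\in C_c^\infty(M_n(\mathbb R))$ and put
$$F(M)=\varphi\big((ME-E)/\epsilon,\ ME'\big).$$
Let $K_R^0F$ be $K_RF$ minus its mean over $Y$.

**Proposition 5.** *For every $0<\vartheta<1$ there is $c>0$ such that*
$$\|K_R^0F\|_2\ll R^{-c}\,V(R)$$
*whenever $\epsilon$ is sufficiently small and $V(R^{1-\vartheta})\ge1$.*

We need one standard consequence of the spectral gap. If $\pi_0$ is the representation of $G$ on $L_0^2(Y)$, there is $p>1$ such that
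$$\|\pi_0(f)\|\ll\|f\|_{L^p(G)}\qquad(f\in C_c(G)).\tag{11}$$
Indeed, some tensor power of $\pi_0$ embeds in a multiple of the regular representation. By the Kunze–Stein theorem, the matrix coefficients of unit vectors of $\pi_0$ are then bounded in some $L^{p'}(G)$ with $p'<\infty$. See [Co] and [GN, Chapter 5]. The value of $p$ is immaterial here.

*Proof.* Write $a\lesssim b$ if $a\ll_\eta R^\eta b$ for every $\eta>0$. Keep $\epsilon$ fixed and put
$$\Phi(t)=\frac{K^0_{e^t}F}{V(e^t)},\qquad L=\frac{\vartheta\log R}{n},\qquad t_j=(1-\vartheta)\log R+jL,\qquad\zeta=e^{-t_0/n}.$$
Then $t_n=\log R$ and $\zeta\ge1/R$. We must bound $\Phi(t_n)$.

Since $|F|\ll1_{\mathcal B}$ for a suitable $C$, Proposition 4 gives
$$\|\Phi(t_j)\|\lesssim1\qquad\text{for each fixed }j\ge0.\tag{A}$$
We will show that $\Phi$ is small at a much later time, and then propagate this back to $t_n$.

**Smallness at late times.** Let $f(g)=F(e^{-t_j/n}g)$. Let $\psi$ be the normalized indicator function of the ball of radius $\epsilon/R$ about $1$ in $G$. Since $F$ is $O(1/\epsilon)$-Lipschitz, we have, after enlarging $C$,
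$$|f(g)-\psi*f(g)|\ll R^{-1}1_{\mathcal B}(e^{-t_j/n}g).$$
The function $\Psi_h(g)=\sum_\gamma\psi(h^{-1}\gamma g)$ is $O(R^{2n^2})$, uniformly for $h\in\Omega$. Moreover
$$\sum_\gamma(\psi*f)(h^{-1}\gamma g)=\int_Gf(b)\,\Psi_h(gb^{-1})\,db.$$
By (8), $\|f\|_p\ll V(e^{t_j})^{1/p}$. Proposition 4 and (11) therefore give
$$\|\Phi(t_j)\|\lesssim R^{-1}+R^{2n^2}V(e^{t_j})^{1/p-1}.$$
Since $V(e^{t_j})\ge R^{j\vartheta/n}$, there is an integer $J\ge n$, depending only on $n,\vartheta,p$, such that
$$\|\Phi(t_j)\|\lesssim\zeta\qquad(J\le j\le J+n).\tag{B}$$

**A differential equation.** Let $\Delta=\det(\partial/\partial M_{ij})$. The operator $\det(M)\Delta$ has order $n$ and is bi-invariant on $\mathrm{GL}_n^+(\mathbb R)$. In the coordinates $M=e^{-t/n}g$, it therefore equals $\sum_{j=0}^nZ_j\partial_t^j$, where the $Z_j$ lie in the centre of the enveloping algebra of $G$ and $Z_n$ is a constant. Cayley's identity
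$$\Delta(\det M)^s=s(s+1)\cdots(s+n-1)(\det M)^{s-1}$$
shows that $Z_n=(-1)^n$. By invariance,
$$\sum_jZ_j\partial_t^j\,K^0_{e^t}F=e^{-t}K^0_{e^t}(\Delta F).$$

Each monomial of $\Delta$ differentiates once in each column, and only $k$ columns of $F$ are localized at scale $\epsilon$. Hence $|\Delta F|\ll\epsilon^{-k}1_{\mathcal B}$. The hypothesis $V(e^{t_0})\ge1$ gives $e^{-t}\epsilon^{-k}\le\zeta$ for $t\ge t_0$.

Decompose $L^2(\Omega;L_0^2(Y))$ as a direct integral of irreducible representations of $G$. The vectors $\Phi(t)$ are smooth, and on each fibre the $Z_j$ act by scalars. Factor the resulting polynomial in $\partial_t$, and shift its roots by $n-1$ to account for the division by $V(e^t)$. By Proposition 4, we obtain measurable scalar functions $\lambda_1,\dots,\lambda_n$ of the fibre such that
$$\Big\|\prod_{i=1}^n(\partial_t-\lambda_i)\,\Phi(t)\Big\|\lesssim\zeta\qquad(t_0\le t\le t_{J+n}).$$
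All estimates below are uniform in the $\lambda_i$. So we may restrict to the fibres where they are bounded, and pass to the limit afterwards.

Define commuting difference operators
$$D_i\Phi(t)=\alpha_i\Phi(t+L)-\beta_i\Phi(t),\qquad(\alpha_i,\beta_i)=\frac{(1,\ e^{\lambda_iL})}{\max(1,|e^{\lambda_iL}|)}.$$
Then
$$D_i\Phi(t)=\int_0^L\alpha_ie^{\lambda_i(L-s)}\,(\Phi'-\lambda_i\Phi)(t+s)\,ds,$$
and the kernel has modulus at most $1$. Since $L\ll\log R$, it follows that
$$\|D_1\cdots D_n\Phi(t_j)\|\lesssim\zeta\qquad(0\le j\le J).\tag{C}$$

**Propagation.** Put $\zeta_i=\zeta^{(2J)^{-i}}$. We show by induction on $i=0,\dots,n$ that
$$\|D_1\cdots D_{n-i}\Phi(t_j)\|\lesssim\zeta_i\qquad(i\le j\le J).$$
The case $i=0$ is (C). Assume the assertion for some $i<n$. Put $v_j=D_1\cdots D_{n-i-1}\Phi(t_j)$ and $(\alpha,\beta)=(\alpha_{n-i},\beta_{n-i})$. By (A), (B) and the induction hypothesis,
$$\|v_j\|\lesssim1,\qquad\|v_J\|\lesssim\zeta_i,\qquad\|\alpha v_{j+1}-\beta v_j\|\lesssim\zeta_i\qquad(i\le j<J).$$
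Split the direct integral into two parts.

- Where $|\beta|<\zeta_{i+1}$, we have $\alpha=1$. On this part $\|v_{j+1}\|\lesssim\zeta_i+\zeta_{i+1}$.
- Where $|\beta|\ge\zeta_{i+1}$, solve backwards from $j=J$. On this part $\|v_j\|\lesssim\zeta_{i+1}^{-J}\zeta_i=\zeta_i^{1/2}\le\zeta_{i+1}$.

This completes the induction. Taking $i=j=n$ gives $\|\Phi(\log R)\|\lesssim\zeta_n$, and $\zeta_n$ is a fixed negative power of $R$. ∎

## 5. Proof of Theorem 1

Write $x=gE$ and $y=hE$ with $g,h\in G$. The map $g\mapsto gE$ is a submersion onto $\mathcal X$, so it suffices to treat almost all $(g,h)$. Put
$$R=T^m,\qquad a_T=R^{1/n}\operatorname{diag}(1_k,T^{-1}1_m)\in G,\qquad V=T^{m(n-1)}\epsilon^{nk}.$$

**Part (a).** Let $\nu_{T,\epsilon}$ be the measure on $M_n(\mathbb R)$ that puts mass $1/V$ at each of the points
$$\xi_\gamma=\big(h^{-1}(\gamma x-y)/\epsilon,\ \ h^{-1}\gamma gE'/T\big),\qquad\gamma\in\Gamma.$$
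With $\varphi$ and $F$ as in Section 4,
$$\nu_{T,\epsilon}(\varphi)=V^{-1}K_RF(ga_T,h).$$

Write $\xi=(\xi_1,\xi_2)$, where $\xi_1$ has $k$ columns. By (7), the mean of $\nu_{T,\epsilon}(\varphi)$ over $g\in Y$ is
$$\kappa\int\varphi(\xi)\,\delta\big(\det(E+\epsilon\xi_1,\xi_2)-1/R\big)\,d\xi.$$
Substitute $\xi_2=(E+\epsilon\xi_1,E')\,\xi_2'$ and use (D). As $\epsilon\to0$ and $T\to\infty$, this mean tends to $\nu(\varphi)$, where
$$d\nu=\kappa\,\delta(\det(E,\xi_2))\,d\xi .$$

Fix $\mu=(1-\vartheta)\mu_0$ with $0<\vartheta<1$. The condition $\epsilon\ge T^{-\mu}$ is exactly $V(R^{1-\vartheta})\ge1$. Right translation by $a_T$ preserves the measure on $Y$. So by Proposition 5, $\nu_{T,\epsilon}(\varphi)$ differs from its mean by $O(T^{-c})$ in $L^2(Y\times\Omega)$.

For fixed $\theta>1$, the squares of these errors are summable over the grid
$$(T,\epsilon)=(\theta^i,\theta^{-j}),\qquad j_0\le j\le\mu i,$$
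where $j_0$ is a large constant. Hence $\nu_{T,\epsilon}(\varphi)\to\nu(\varphi)$ almost everywhere as $j\to\infty$ along this grid.

Apply this to a countable dense family of test functions, to rational $\theta$ and $\vartheta$, and to an exhaustion of $G$ by compact sets $\Omega$. For almost every $(g,h)$, we get $\nu_{T,\epsilon}\to\nu$ vaguely along each of these grids.

For general $(T,\epsilon)$, round both parameters up to the grid. This preserves $\epsilon\ge T^{-\mu}$, and it rescales $\xi_1$ and $\xi_2$ by factors in $[\theta^{-1},1]$. Letting $\theta\to1$ shows that $\nu_{T,\epsilon}\to\nu$ vaguely as $\epsilon\to0$, uniformly in $T\ge\epsilon^{-1/\mu}$.

Now use the norms of Theorem 1, and define
$$\mathcal A=\{\xi:\ \|h\xi_1\|\le1,\ \|h(0,\xi_2)g^{-1}\|\le1\},\qquad c(x,y)=\nu(\mathcal A).\tag{12}$$
The set $\mathcal A$ is the unit ball of a norm. The measure $\nu$ is nonzero, locally finite and homogeneous under dilations. Hence $0<\nu(\mathcal A)<\infty$, and every dilate of $\mathcal A$ has $\nu$-null boundary.

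For $\xi=\xi_\gamma$ we have
$$(\gamma x-y)/\epsilon=h\xi_1,\qquad\gamma/T=h\big((E+\epsilon\xi_1)/T,\ \xi_2\big)g^{-1}.$$
So the conditions defining $N$ say that $\xi_\gamma$ lies in a set between $(1-o(1))\mathcal A$ and $(1+o(1))\mathcal A$. Therefore $N/V\to\nu(\mathcal A)$.

The same computation applied to the mean shows, for every $(g,h)$, that the Haar measure of $\{b\in G:\|b\|\le T,\ \|bx-y\|\le\epsilon\}$ is asymptotic to $\nu(\mathcal A)V$. Thus (12) depends only on $x$ and $y$.

**Part (b).** Let $\mu>\mu_0$, and restrict $g,h$ to a compact set. Suppose $N(x,y;T',T'^{-\mu})\ge1$ for some $T'\in[T/2,T]$. Then $K_R1_{\mathcal B}(ga_T,h)\ge1$, with $\epsilon=T^{-\mu}$ and a suitable $C$.

By (8), this event has measure $O(T^{-nk(\mu-\mu_0)})$. That is summable over $T=2^i$, and the Borel–Cantelli lemma gives (b).

Finally, (b) gives $\mu(x,y),\hat\mu(x,y)\le\mu_0$ and $y\notin\Gamma x$. Part (a) gives $\hat\mu(x,y)\ge\mu_0$. Since $y\notin\Gamma x$, we also have $\mu(x,y)\ge\hat\mu(x,y)$. ∎
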